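\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\WF}{\mathrm{WF}_a}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Nowhere analytic fundamental solutions]{Nowhere analytic fundamental solutions\\ for homogeneous H\"ormander operators\\ via abnormal leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, on the free Carnot group of step three with $m\geq1026$ generators, the fundamental solution of the sub-Laplacian is not real-analytic near any point. In particular it has no closed form, even locally. On free groups of step two, by contrast, it is analytic off an algebraic hypersurface. We first show, for sums of squares of polynomial vector fields, that the analytic wave front set of a fundamental solution contains every abnormal leaf of constant rank issuing from the pole. We then construct leaves lying over complex curves of large genus, and we use the monodromy of their periods to prove that they fill a dense subset of the group.
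\end{abstract}
\maketitle

\section{Introduction}
Let $\LL=\sum_{j=1}^mX_j^2$ be a H\"ormander operator on $\R^n$. Suppose that the $X_j$ are linearly independent and homogeneous of degree $1$ for a family of dilations of homogeneous dimension greater than $2$. Then $\LL$ has a global fundamental solution $\Gamma$, smooth away from the pole and vanishing at infinity. This is due to Folland \cite{F75} for sub-Laplacians on Carnot groups, and to Biagi and Bonfiglioli \cite{BB} in general. In \cite{BB}, $\LL$ is lifted to a Carnot group $\G$, and $\Gamma$ is obtained by integrating the fundamental solution $\Gamma_\G$ over the fibers of the lifting. Thus $\Gamma$ is as explicit as $\Gamma_\G$ is. Every Carnot group is a quotient of a free one, so the problem of computing $\Gamma$ leads to the free groups.

Formulas for $\Gamma_\G$ are classical in step two, but none of the same kind is known in higher step. Closed formulas produce functions which are real-analytic on large sets, so one may first ask where $\Gamma$ is analytic.

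\begin{ex}\label{ex.H}
For $X_1=\de_{x_1}-\frac{x_2}2\de_t$ and $X_2=\de_{x_2}+\frac{x_1}2\de_t$ one has $\Gamma=c\,(|x|^4+16t^2)^{-1/2}$, which is analytic away from the pole. If we add $X_3=\de_{x_3}$, the new fundamental solution fails to be analytic on the $x_3$-axis, where its Fourier transform in $t$ decays only like $\exp(-|x_3||\tau|^{1/2})$. It is analytic everywhere else.
\end{ex}

The aim of this paper is to show that in step three the singularities can occupy the whole group. The axis in Example \ref{ex.H} is an abnormal curve, and our procedure has two parts: we prove that such curves always carry singularities, and we find enough of them.

For the first part, let $X_1,\dots,X_m$ ($m\geq2$) be real vector fields with polynomial coefficients, as homogeneous fields always are. Write the points of $\R^n$ as $y=(x,t)$ and the covectors as $\eta=(\xi,\tau)$, and assume that the coefficients do not depend on $t$. We allow the variables $t$ to be absent. Let $p_j(x,\xi,\tau)$ be the real symbol of $X_j$. We fix a value $\lambda$ of $\tau$ and set, for $\rho=(x,t,\xi)$,
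\begin{gather*}
H_j=\de_\xi p_j\cdot\de_x+\de_\tau p_j\cdot\de_t-\de_xp_j\cdot\de_\xi,\qquad B=(H_ip_j)_{i,j\leq m}\qquad(\text{at }\tau=\lambda),\\
\Sigma_\lambda=\{\rho:\ (\xi,\lambda)\neq0,\ p_1(x,\xi,\lambda)=\dots=p_m(x,\xi,\lambda)=0\}.
\end{gather*}

\begin{defi}
A point of $\Sigma_\lambda$ is \emph{regular} if the vectors $\de_\xi p_j$ are independent there and the skew-symmetric matrix $B$ has constant rank on $\Sigma_\lambda$ nearby. A \emph{null field} is a smooth local vector field $Y=\sum\mathbf k_jH_j$ on the manifold of regular points, with $B\mathbf k=0$. A \emph{leaf} is the set of points reached from a regular point by following finitely many integral curves of null fields.
\end{defi}

These integral curves are abnormal extremals. The rank is only required to be constant on the slice $\tau=\lambda$, and this freedom is essential for us. We denote by $\WF$ the analytic wave front set.

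\begin{thm}\label{thm.leaf}
In the above setting, let $\Gamma$ be a tempered distribution with $\LL\Gamma=-\mathrm{Dir}_0$. If a leaf contains a point over $y=0$, then $(\rho,\lambda)\in\WF(\Gamma)$ for every point $\rho$ of that leaf.
\end{thm}

After a translation, this applies to all the fundamental solutions of \cite{BB}.

For the second part, we look at leaves which cover a complex algebraic curve $C$. A loop in $C$ lifts to an abnormal path whose endpoint is given by periods and iterated integrals. If $C$ is an intersection of $k$ quadrics, it has exponentially many independent loops, while the dimension of the group is polynomial in $k$. We prove that, generically, the leaf is dense in the set cut out by its obvious conservation laws. These laws are linear in the covector, so we can solve them for a prescribed endpoint. This gives our main result.

\begin{thm}\label{thm.main}
Let $\G$ be the free Carnot group of step three with $m\geq1026$ generators, and let $\Gamma$ be the fundamental solution of a sub-Laplacian on $\G$, with pole at the identity and vanishing at infinity. Then $\Gamma$ is not real-analytic on any nonempty open subset of $\G$.
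\end{thm}

Consequently there is no open set on which $\Gamma$ is algebraic, or solves a holonomic system, or is definable in $\R_{\mathrm{an},\exp}$, since all such functions are analytic on a dense open set (see \cite{DM} for the last class). Nor can $\Gamma$ be written, near any point, as an integral of holomorphic functions with an integrable bound on a complex neighborhood of that point.

The step in Theorem \ref{thm.main} cannot be lowered (Example \ref{ex.two}), and nowhere analytic examples exist in every step $\geq3$ (Example \ref{ex.all}). The number $1026$ comes from the proof and is not claimed to be optimal. We do not decide the case of free groups of small rank or of higher step.\medskip

We close with some comments on the literature. Explicit fundamental solutions and heat kernels in step two are due to Folland \cite{F73}, Gaveau \cite{Ga}, Cygan \cite{Cy}, Kaplan \cite{Ka}, and Beals, Gaveau and Greiner \cite{BGG}. For two groups of step three, Boscain, Gauthier and Rossi \cite{BGR} express the heat kernel through that of the quartic oscillator. The lack of a satisfactory formula in step $\geq3$ is pointed out, for instance, in \cite{LMZ}.

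The failure of analytic hypoellipticity goes back to Baouendi and Goulaouic \cite{BG}; see also M\'etivier \cite{Me}, Helffer \cite{He} and Christ \cite{Ch}. Those results produce some non-analytic solution, and they are compatible with $\Gamma$ being analytic off a thin set. The role of null curves in the characteristic set was recognized by Treves \cite{Tr}, and Francsics and Hanges \cite{FH} relate them to singularities of Szeg\H{o} kernels. When the rank is constant on the whole characteristic manifold, propagation along the leaves away from the source is known \cite{BS,Me,GSS,Sj83}. Theorem \ref{thm.leaf} adds that the pole does emit singularities along every leaf, and it weakens the rank condition. Its proof uses Sj\"ostrand's method of deforming the weight of an FBI transform \cite{Sj82}. The Gaussian that freezes $\tau$ is in the spirit of Tataru's Carleman estimates \cite{Ta}.

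The size of the abnormal set of Carnot groups is studied in \cite{LMOPV}. Lerario, Rizzi and Tiberio \cite{LRT}, and then Wang and Zelenko \cite{WZ}, have constructed smooth, non-analytic distributions in which every point is an abnormal endpoint. They too accumulate displacements along abnormal loops, using infinitely many bumps. Our loops come from the topology of an algebraic curve, and we need and prove only density.\medskip

The paper is organized as follows. Section \ref{sec.max} contains a general maximum principle, from which Theorem \ref{thm.leaf} is derived in Section \ref{sec.leaf}. In Section \ref{sec.free} we recall a model of the free group and construct the leaves, and in Section \ref{sec.closure} we compute their closures. Theorem \ref{thm.main} is proved in Section \ref{sec.proof}, and Section \ref{sec.ex} gives examples. An algebraic computation is postponed to the Appendix.

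\section{A general maximum principle for the FBI transform}\label{sec.max}
Let $P=\sum_\alpha c_\alpha(z,h)(h\de_z)^\alpha$ be a finite sum, with $c_\alpha$ polynomial in $z\in\C^n$ and in the small parameter $h>0$. Set $q(z,\theta)=\sum c_\alpha(z,0)\theta^\alpha$. For a real function $\Phi$ we write $\Phi''[w]$ for its real Hessian form, and $\|u\|_{S,\Phi}=\sup_S|u|e^{-\Phi/h}$. Dot products are bilinear.

\begin{defi}
We call $z$ a \emph{contact point} of $\Phi$ if there is a complex symmetric matrix $M$ such that, with $q$ and its derivatives evaluated at $(z,2\de_z\Phi(z))$,
\[
q=0,\qquad q_z+Mq_\theta=0,\qquad \Re(Mw\cdot w)\leq\Phi''(z)[w]\quad\text{for all }w\in\C^n.
\]
\end{defi}

The next lemma is a sup-norm version of the usual Carleman estimate under a bracket condition.

\begin{lem}\label{lem.max}
Let $D\subset\C^n$ be compact and let $D'$ be a compact subset of its interior. Suppose that $\Phi_h\to\Phi$ in $C^2$ near $D$, and that $\Phi$ has no contact point in $D'$. Then, for small $h$ and every entire function $u$,
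\[
\|u\|_{D,\Phi_h}\leq C\big(h^{-1/2}\|Pu\|_{D,\Phi_h}+\|u\|_{D\setminus D',\Phi_h}\big).
\]
\end{lem}
\begin{proof}
Otherwise there are a sequence $h\to0$ and functions $u_h$ such that $\|u_h\|_{D,\Phi_h}=1$ is attained at $z_h\to z_0\in D'$, and $\|Pu_h\|_{D,\Phi_h}=o(\sqrt h)$. Put $\theta_h=2\de_z\Phi_h(z_h)$ and
\[
f_h(w)=e^{-\theta_h\cdot w/\sqrt h}\,u_h(z_h+\sqrt h\,w)/u_h(z_h).
\]
By Taylor's formula, $|f_h(w)|\leq\exp(\frac12\Phi''(z_0)[w]+o(1))$ locally uniformly. A subsequence converges to an entire $f$ with $f(0)=1$ and $|f|\leq\exp(\frac12\Phi''(z_0)[\cdot])$. Hence $f'(0)=0$, and $M=f''(0)$ satisfies the inequality in the definition. The bound on $Pu_h$ reads
\[
q(z_h,\theta_h)f_h+\sqrt h\,(q_z\cdot w+q_\theta\cdot\de_w)f_h=o(\sqrt h).
\]
At $w=0$ this gives $q(z_h,\theta_h)=o(\sqrt h)$. In the limit $(q_z\cdot w+q_\theta\cdot\de_w)f=0$, and differentiating at $0$ we get $q_z+Mq_\theta=0$. So $z_0$ is a contact point.
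\end{proof}

For $0<\kappa\leq1$ let $K(x,t)=(x,\kappa t)$. We identify $(y,\eta)\in\R^{2n}$ with $z=\eta+iKy$, and we set
\[
T_\kappa u(z)=\int e^{-(iz\cdot y'+\frac12Ky'\cdot y')/h}u(y')\,dy',\qquad\Phi_0=\tfrac12Ky\cdot y,\qquad \mathcal F_\kappa u=e^{-\Phi_0/h}\,T_\kappa u.
\]
For tempered $u$ and bounded $\eta$ one has $\mathcal F_\kappa u=O(h^{-N}(1+|y|)^N)$ for some $N$. We use two standard facts (see \cite[Ch.~3]{Ma} and \cite[Thm.~8.6.1]{Ho}). A point with $\eta\neq0$ lies outside $\WF(u)$ if and only if $\mathcal F_\kappa u=O(e^{-c/h})$ near it for some $c>0$, whatever $\kappa$ is. Away from the pole, $\WF(\Gamma)$ lies in the zero set of $\mathsf p=\sum p_j^2$.

A wide Gaussian is the convolution of a narrower Gaussian with another one. Therefore, for $\kappa<1$,
\begin{equation}\label{eq.conv}
|\mathcal F_\kappa u(x,t,\eta)|\leq C_\kappa h^{-n}\int e^{-\kappa|t'-t|^2/2h}\,|\mathcal F_1u(x,t',\eta)|\,dt'.
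\end{equation}
The map $T_\kappa$ turns multiplication by $y$ into $ih\de_z$, and $-ih\de_y$ into $z+Kh\de_z$. So $-h^2\LL$ becomes an operator $P$ as above, and
\begin{equation}\label{eq.P}
q(z,\theta)=\mathsf p(i\theta,z+K\theta),\qquad P\,T_\kappa\Gamma=h^2 .
\end{equation}

\begin{lem}\label{lem.contact}
Let $(y,\eta)$ be a contact point of $\Phi_0-\phi$. Put
\[
y^c=y-K^{-1}\phi_y-i\phi_\eta,\qquad\eta^c=\eta-K\phi_\eta+i\phi_y,
\]
and let $V=(V_y,V_\eta)=(\mathsf p_\eta,-\mathsf p_y)(y^c,\eta^c)$. Then
\begin{equation}\label{eq.contact}
\mathsf p(y^c,\eta^c)=0,\qquad\Im(V_y\cdot\overline{V_\eta})+\phi''(V,\overline V)\leq0.
\end{equation}
\end{lem}
\begin{proof}
Since $2\de_z=\de_\eta-iK^{-1}\de_y$, the point $(i\theta,z+K\theta)$ is $(y^c,\eta^c)$. This gives the first relation. Extend $z(y,\eta)=\eta+iKy$ complex-linearly. Then $z(V)=iq_\theta$ and $V_y=q_z$, so $Mz(V)=-iV_y$. Write $V=V_1+iV_2$ with $V_1,V_2$ real. By the symmetry of $M$,
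\[
\sum_{l=1,2}\Re\big(Mz(V_l)\cdot z(V_l)\big)=\Re\big(Mz(V)\cdot z(\overline V)\big)=KV_y\cdot\overline{V_y}+\Im(V_y\cdot\overline{V_\eta}).
\]
The left side is at most $\sum_l(\Phi_0-\phi)''[V_l]=KV_y\cdot\overline{V_y}-\phi''(V,\overline V)$.
\end{proof}

\section{Analytic singularities along the leaves}\label{sec.leaf}
Let $\mathcal W=\{\rho:(\rho,\lambda)\in\WF(\Gamma)\}$, and let $\rho_0$ be a regular point of $\Sigma_\lambda$. For a smooth function $\psi(\rho)$ put $\mathbf g=(H_j\psi)_j$. We say that $\psi$ is \emph{adapted} if $\psi(\rho_0)=0$, $\mathbf g(\rho_0)\neq0$, and $B\mathbf g=0$ on $\Sigma_\lambda$ near $\rho_0$.

The last condition can always be achieved without changing $\psi$ on $\Sigma_\lambda$. Indeed, adding $\sum c_jp_j$ to $\psi$ changes $\mathbf g$ to $\mathbf g+Bc$ on $\Sigma_\lambda$. We take $c=-B^+\mathbf g$ there, where the Moore--Penrose inverse $B^+$ is smooth because the rank is constant.

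Given an adapted $\psi$, let $L$ be a Lipschitz constant of $\chi=\psi+|\rho-\rho_0|^2$ near $\rho_0$. For parameters $R,\mu,\delta>0$ we set
\begin{gather*}
\kappa=128L^2\mu\delta,\qquad\tau=\lambda+\kappa\sigma,\qquad\Psi=\psi(\rho)-|\sigma|^2,\qquad f(s)=(e^{\mu s}-1)/\mu,\\
D=\{|\Psi|\leq\tfrac1\mu,\ |\rho-\rho_0|^2+|\sigma|^2\leq R^2\},\qquad
D'=\{|\Psi|\leq\tfrac1{2\mu},\ |\rho-\rho_0|^2+|\sigma|^2\leq\tfrac{R^2}2\}.
\end{gather*}
Let $\psi_\delta$ differ from $\psi$ by an affine function with coefficients $O(\delta)$, and put
\[
\phi=\delta f(\psi_\delta(\rho)-|\sigma|^2),\qquad\Phi=\Phi_0-\phi .
\]

\begin{prop}\label{prop.weight}
Let $\psi$ be adapted, and suppose that
\begin{equation}\label{eq.touch}
\psi\leq-|\rho-\rho_0|^2\quad\text{on $\mathcal W$ near $\rho_0$.}
\end{equation}
If we take $R$ small, then $\mu$ large, then $\delta$ small, the following hold:
\begin{enumerate}
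\item[(a)] $\Phi$ has no contact point in $D$;
\item[(b)] $\|T_\kappa\Gamma\|_{D\setminus D',\Phi}=O(e^{-\delta/(4\mu h)})$ as $h\to0$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Consider a contact point in $D$. Let $\eps=\delta f'(\psi_\delta-|\sigma|^2)$, which lies in $[\delta/3,3\delta]$, and let $\omega=\eps+\kappa R\leq\eps(1+C\mu R)$. In this part all constants are independent of $R,\mu,\delta$. We have
\[
(x^c,\xi^c,\tau^c)=(x,\xi,\lambda)+(\text{a real vector of size }O(\omega))+i\eps\,(-\de_\xi\psi_\delta,\de_x\psi_\delta,\de_t\psi_\delta).
\]
The value of $t^c$ is irrelevant, since the $p_j$ do not depend on $t$. For $a_j=p_j(x^c,\xi^c,\tau^c)$ we get
\[
\Re a_j=p_j(x,\xi,\lambda)+O(\omega),\qquad\Im a=\eps\,(\mathbf g(\rho)+O(\omega)).
\]
From $\sum a_j^2=0$ we obtain $|\Re a|=|\Im a|=O(\eps)$. So $\rho$ is within $O(\omega)$ of $\Sigma_\lambda$. Since $\psi$ is adapted, $B(\rho)\Im a=O(\eps\omega)$.

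The vector $V$ has no $\tau$-component, and $V=2\sum a_jH_j(\rho)+O(\eps\omega)$. Therefore
\[
\Im(V_y\cdot\overline{V_\eta})=-4\sum_{i,j}B_{ij}\,\Im a_i\,\Re a_j+O(\eps^2\omega)=O(\eps^2\omega).
\]
On the other hand $\Im d\psi_\delta(V)=2\eps|\mathbf g|^2+O(\eps\omega)$, whence
\[
\phi''(V,\overline V)=\eps\big(\mu|d\psi_\delta(V)|^2+\psi''(V,\overline V)\big)\geq\eps^3(c\mu-C).
\]
The expression in \eqref{eq.contact} is thus at least $\eps^3(c\mu-C-C\mu R)$. This is positive for small $R$ and large $\mu$, a contradiction.

(b) We must bound $|\mathcal F_\kappa\Gamma|e^{\phi/h}$. Where $\Psi<-1/(2\mu)$ we have $\phi\leq-\delta/(3\mu)$, and the polynomial bound on $\mathcal F_\kappa\Gamma$ suffices.

On the rest of $D\setminus D'$ we have $\chi=\Psi+|\sigma|^2+|\rho-\rho_0|^2\geq1/(2\mu)$, provided $\mu\geq2/R^2$. Hence $\chi(x,t',\xi)\geq1/(4\mu)$ whenever $|t'-t|\leq r:=1/(4L\mu)$. By \eqref{eq.touch}, these points lie in a compact set which is disjoint from $\mathcal W$ and independent of $\delta$. For small $\delta$ we then have $\mathcal F_1\Gamma(x,t',\xi,\tau)=O(e^{-c_\mu/h})$ there, with $c_\mu>0$ independent of $\delta$. Now \eqref{eq.conv} gives
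\[
|\mathcal F_\kappa\Gamma|\leq Ch^{-N'}\big(e^{-c_\mu/h}+e^{-\kappa r^2/2h}\big).
\]
Since $\kappa r^2/2=4\delta/\mu$ and $\phi\leq2\delta/\mu$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.leaf}]
\emph{Step 1: propagation.} We show that, in the regular part of $\Sigma_\lambda\cap\{y\neq0\}$, the set $\mathcal W$ is invariant under every null field $Y$. By Bony's invariance theorem \cite[Thm.~8.5.11]{Ho}, it is enough to prove that $Y\psi_0(\rho_0)=0$ whenever $\psi_0$ is smooth on $\Sigma_\lambda$ and $\psi_0|_{\mathcal W}$ has a local maximum $0$ at $\rho_0\in\mathcal W$.

Suppose not. Then $\psi_0-|\rho-\rho_0|^2$ has an adapted extension $\psi$, which satisfies \eqref{eq.touch}. Take $\psi_\delta=\psi$. Since $y$ stays away from $0$ on $D$, we have $\Phi\geq c\kappa-2\delta/\mu\geq\delta/\mu$ for large $\mu$. By \eqref{eq.P}, Lemma \ref{lem.max} and Proposition \ref{prop.weight}, $\|T_\kappa\Gamma\|_{D,\Phi}$ is exponentially small. As $\Phi=\Phi_0$ at $(\rho_0,\lambda)$, this gives $\rho_0\notin\mathcal W$, a contradiction.\medskip

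\emph{Step 2: the pole.} Let $\rho_0=(0,0,\xi_0)$ be regular, and let $Y$ be a null field with coefficients $\mathbf k\neq0$ at $\rho_0$. Choose $\mathbf k'\in\R^m$ orthogonal to $\mathbf k$ and of the same length. Then choose $\nu,\nu'$ with $\nu\cdot\de_\xi p_j=\mathbf k_j$ and $\nu'\cdot\de_\xi p_j=\mathbf k'_j$ at $\rho_0$. Consider the adapted function
\[
\psi=\nu\cdot x-2|\rho-\rho_0|^2+\sum c_jp_j-C_0\sum p_j^2 ,
\]
where $c$ is the correction described at the beginning of the section. We have $c(\rho_0)=0$, because $B\mathbf k=0$. So $d\psi(\rho_0)=\nu\cdot dx$, and for large $C_0$ we have $\psi''\leq-2I$ near $\rho_0$.

We claim that \eqref{eq.touch} fails. Suppose it holds. Put $\rho_*=(\delta\nu,0,\xi_0+\delta\nu')$, and let $z_*=(\xi_0+\delta\nu'+i\delta\nu,\lambda)$ be the corresponding point of $\C^n$. Then
\begin{equation}\label{eq.zero}
q(z_*,0)=\sum_jp_j(0,z_*)^2=\delta^2\sum_j(\mathbf k'_j+i\mathbf k_j)^2=0 .
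\end{equation}
Choose $\psi_\delta$ with $\psi_\delta(\rho_*)=0$ and $d\psi_\delta(\rho_*)=\nu\cdot dx$. With $x'=x-\delta\nu$ and $\varrho^2=|\rho-\rho_*|^2+|\sigma|^2$, concavity gives $\psi_\delta-|\sigma|^2\leq\nu\cdot x'-\varrho^2$. On $D$ we deduce
\[
\phi\leq\delta f(\nu\cdot x')-\tfrac\delta3\varrho^2\leq\delta\,\nu\cdot x'+C_\mu\delta|x'|^2-\tfrac\delta3\varrho^2 .
\]
Also $\Phi_0-\Phi_0(z_*)\geq\delta\,\nu\cdot x'+\frac12|x'|^2$. So for small $\delta$ the function $\Phi^*=\Phi-\Phi_0(z_*)$ vanishes at $z_*$ and is at least $\delta\varrho^2/3$ on $D$. Since $\Phi_0(z_*)=O(\delta^2)$, the norm $\|T_\kappa\Gamma\|_{D\setminus D',\Phi^*}$ is still exponentially small.

Fix such a $\delta$. Let $z_h$ maximize $|T_\kappa\Gamma|$ on the ball $|z-z_*|\leq h^{1/4}$, and let $\Phi_h$ be $\Phi^*$ minus its first-order Taylor polynomial at $z_h$. Then $\Phi_h\to\Phi^*$ in $C^2$ and $\Phi_h(z_h)=0$. Moreover $\Phi_h\geq0$ on $D$ for small $h$, because the minimum of $\Phi^*$ is unique and nondegenerate. Lemma \ref{lem.max} and \eqref{eq.P} give $T_\kappa\Gamma=O(h^{3/2})$ on the ball. By Cauchy's estimates and \eqref{eq.zero},
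\[
h^2=(P\,T_\kappa\Gamma)(z_*)=O(h^{3/4})\,O(h^{3/2}),
\]
which is absurd. This proves the claim.

Hence there are points $\rho_l\in\mathcal W$ tending to $\rho_0$ with $\psi(\rho_l)>-|\rho_l-\rho_0|^2$. By concavity $\nu\cdot x>0$ at $\rho_l$. In particular $\rho_l$ is not over the pole, so it lies in $\Sigma_\lambda$. Since $Y(\nu\cdot x)=|\mathbf k|^2>0$ at $\rho_0$, the forward trajectories of the $\rho_l$ avoid $\{y=0\}$ for a fixed short time. By Step 1 they lie in $\mathcal W$. As $\mathcal W$ is closed, it contains a short forward trajectory of $\rho_0$.\medskip

\emph{Step 3.} Points over $y=0$ belong to $\mathcal W$, because $\WF(\Gamma)\supset\WF(\mathrm{Dir}_0)$. Any other point of the leaf is joined to such a point by a chain of integral curves. We apply Step 2 at the last visit of the chain to $\{y=0\}$, and Step 1 from there on.
\end{proof}

\section{Leaves over complex curves in the free group}\label{sec.free}
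The \emph{degree} of a polynomial $1$-form is the degree of its coefficients. Let $A^1,\dots,A^b$ be homogeneous real $1$-forms on $\R^m$ which are a basis of the forms of degree $\leq2$ modulo the exact ones. The vector fields
\[
X_j=\de_{x_j}+\sum_lA^l(\de_{x_j})\,\de_{t_l}
\]
generate a Lie algebra of step three which spans every tangent space of $\R^{m+b}$. As $b=\binom m2+(m^3-m)/3$, this algebra is free. We take $\R^{m+b}$ with these fields as our model of $\G$. All sub-Laplacians on $\G$ differ by automorphisms, so we may assume $\LL=\sum X_j^2$.

If $g\in\G$ is the endpoint of the horizontal lift of a path $\gamma$ starting at $0\in\R^m$, we put $\pair g\alpha=\int_\gamma\alpha$ for $\deg\alpha\leq2$. This depends only on $g$. The group law is concatenation:
\begin{equation}\label{eq.law}
x(gg')=x(g)+x(g'),\qquad\pair{gg'}\alpha=\pair g\alpha+\pair{g'}{\alpha(\cdot+x(g))}.
\end{equation}
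The subgroup $\G'=\{x=0\}$ is the dual space of the forms modulo the exact ones. If $A=\sum\lambda_lA^l+(\text{an exact form})$ and $\lambda\neq0$, then $\Sigma_\lambda$ is a graph over $\G$, the field $H_j$ projects to $X_j$, and $B=dA$. So the leaves are swept out by the horizontal lifts of paths tangent to $\ker dA$, in the open set where the rank of $dA$ is locally constant.

Given $m\geq1026$, choose $k=4^N$ with $N\geq4$ and $4k+2\leq m<16k+2$. We write
\[
x=(w,v,r)\in\C^{k+1}\times\C^k\times\R^{m-4k-2},\qquad\zeta=(w,v),\qquad U=\{w=0\}.
\]
Let $\Lambda$ be the vector space of holomorphic forms
\[
\Omega=\sum_{i=1}^kF_i(w)\,dv_i+\Theta ,
\]
where $\deg F_i\leq2$, $F_i(0)=0$, and $\Theta$ is a form on $\C^{k+1}$ of degree $\leq2$. We always put $A=\Re\Omega$ and $C=\{F_1=\dots=F_k=0\}\subset\C^{k+1}$.

Let $\Lambda^\circ$ be the Zariski open set where the homogenized equations define a smooth curve $\overline C$, transversal to the hyperplane at infinity. Such a complete intersection is connected and projectively normal. It has genus $1+2^{k-1}(k-2)$, and it has $2^k$ points at infinity. We shall use these consequences:
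\begin{itemize}
\item a polynomial of degree $\leq2$ vanishing on $C$ is a linear combination of the $F_i$;
\item a holomorphic function on $C$ which is $O(|w|^d)$ at infinity is the restriction of a polynomial of degree $\leq d$;
\item the quadratic parts of the $F_i$ are linearly independent, and no vector $e\neq0$ makes all the derivatives $\de_eF_i$ constant.
\end{itemize}

Let $\Omega\in\Lambda^\circ$. For $w$ near $C$, the form $d\Omega$ has complex rank $2k$. A vector $(\dot w,\dot v,\dot r)$ lies in $\ker dA$ exactly when
\begin{equation}\label{eq.ker}
dF_i(\dot w)=0\quad(1\leq i\leq k),\qquad\sum\dot v_i\,dF_i=\iota_{\dot w}d\Theta .
\end{equation}
The second equation determines $\dot v_i=\beta_i(\dot w)$, where the $\beta_i$ are holomorphic $1$-forms on $C$. By transversality, $|\beta_i|\leq C|dw|$ at infinity. We call a path from $0$ \emph{admissible} if $w$ stays in $C$ and $dv=\beta$; the component $r$ is free. The endpoints of the lifts of admissible paths form a set $\mathcal O_\Omega\subset\G$. By Theorem \ref{thm.leaf},
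\begin{equation}\label{eq.sing}
\text{$\Gamma$ is not analytic at any point of the closure of $\mathcal O_\Omega$.}
\end{equation}

If the coefficients of a form $\alpha$ depend only on $w$ and $\overline w$, we write $\alpha^\flat$ for the form obtained by restricting $w$ to $C$ and replacing $dv$ by $\beta$. Let $E_d$ be the space of holomorphic forms in $d\zeta$ whose coefficients are polynomials in $w$ of degree $\leq d$. Put $\mathcal K_d=\{\alpha\in E_d:\alpha^\flat=0\}$.

\begin{prop}\label{prop.generic}
Every $\Omega\in\Lambda$ outside a meagre set belongs to $\Lambda^\circ$ and has the following properties.
\begin{enumerate}
\item[(G1)] $\mathcal K_0=0$ and $\mathcal K_1=\{\iota_ed\Omega:e\in\C^{2k+1}\}$. The space $\mathcal K_2$ is spanned by the forms $\ell(w)\,\iota_ed\Omega$, with $\ell$ affine, and the forms $F_i\,d\zeta_a$.
\item[(G2)] If $\alpha\in E_d$, $d\leq2$, and $\Re\alpha^\flat$ has integer periods on $C$, then $\alpha\in dQ+\mathcal K_d$ for some polynomial $Q(w)$.
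\end{enumerate}
\end{prop}
We call such forms $\Omega$ \emph{generic}.
\begin{proof}
Property (G1) is proved in the Appendix. For (G2), we pass to the universal cover $\widetilde\Lambda$ of $\Lambda^\circ$ and identify all the spaces $H^1(C,\C)$ with a fixed space $H$. The monodromy preserves the subspace $H_1=H^1(\overline C,\C)$. It acts irreducibly on $H_1$, by Lefschetz theory for pencils of quadric sections of a complete intersection surface \cite[\S5]{De}. It also acts irreducibly on $H_2=H/H_1$, because it induces all permutations of the points at infinity \cite[Ch.~III, \S1]{ACGH}. The normalization $F(0)=0$ only marks a point on the connected curve $C$, so it does not affect these facts. Both $H_1$ and $H_2$ have dimension at least $2^k-1$, while
\[
2e^2<2^k-1,\qquad\text{where }e=\dim E_2=(2k+1)\tbinom{k+3}2 .
\]
The map $\pi_\Omega:E_2\to H$, $\alpha\mapsto[\alpha^\flat]$, is holomorphic in $\Omega\in\widetilde\Lambda$. Let $\mathcal H_\Omega$ be its image and $e_0$ its maximal rank.

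We first claim that, for any subspaces $S,S'\subset H$ of dimension $\leq e$, some monodromy transformation $\gamma$ has $\gamma S\cap S'=0$. It suffices to prove this for the associated graded subspaces $S_1\oplus S_2$ and $S_1'\oplus S_2'$ of $H_1\oplus H_2$. The Zariski closure of the monodromy group on $H_1\oplus H_2$ is reductive. A maximal compact subgroup is Zariski dense in it, hence irreducible on each $H_i$. Let $\Pi,\Pi'$ be the orthogonal projections on the two graded subspaces, for an invariant metric. By Schur's lemma, the average of $\operatorname{tr}(\gamma\Pi\gamma^{-1}\Pi')$ over the compact group is
\[
\sum_{i=1,2}\dim S_i\,\dim S_i'/\dim H_i<1 .
\]
So some element makes the intersection trivial. This condition is Zariski open, and the claim follows.

By the claim, some minor of order $2e_0$ of $(\pi_\Omega,\overline{\pi_{\Omega'}})$ is not identically zero on $\widetilde\Lambda\times\widetilde\Lambda$. It is holomorphic in $\Omega$ and antiholomorphic in $\Omega'$, so it is not identically zero on the diagonal. Thus, off a proper real-analytic subset, $\mathcal H_\Omega+\overline{\mathcal H_\Omega}$ is a direct sum of dimension $2e_0$.

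Now fix an integer class $c\neq0$, and suppose that $c\in\mathcal H_\Omega+\overline{\mathcal H_\Omega}$ on an open set. By analytic continuation of minors, this holds wherever the sum has dimension $2e_0$. Then the whole monodromy orbit of $c$ lies in one space of dimension $2e_0<2^k-1$, contradicting irreducibility. So, off a meagre set, the sum is direct and contains no nonzero integer class.

For such $\Omega$ and for $\alpha$ as in (G2), we get first $[\Re\alpha^\flat]=0$ and then $[\alpha^\flat]=0$. A primitive of $\alpha^\flat$ is $O(|w|^{d+1})$, so it is the restriction of a polynomial $Q$ of degree $\leq d+1$. Then $\alpha-dQ\in\mathcal K_d$.
\end{proof}

\section{The closure of a leaf}\label{sec.closure}
Throughout this section $\Omega$ is generic. Let $\mathcal T_0=0$. For $d=1,2$ let $\mathcal T_d$ be the space of forms $\iota_ZdA$, where $Z$ is a real polynomial vector field on $\R^m$ of degree $\leq d-1$. Equivalently, $\mathcal T_d$ is the real span of the forms $\Re(\ell\,\iota_ed\Omega)$, where $\ell$ is a complex-valued polynomial on $\R^m$ of degree $\leq d-1$.

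These forms vanish along admissible paths. The spaces $\mathcal T_d$ are invariant under translations by $U$, because $dA$ is. Since $dF_i=-\iota_{\de_{v_i}}d\Omega$ and $F_i\,d\ell=d(F_i\ell)-\ell\,dF_i$, property (G1) shows that $\Re\mathcal K_d\subset\mathcal T_d$ modulo exact polynomial forms.

\begin{lem}\label{lem.periods}
Let $\alpha$ be a real form of degree $\leq d\leq2$ whose coefficients depend only on $w,\overline w$. Suppose that $\pair g\alpha\in\Z$ for all $g\in\mathcal O_\Omega$ with $w(g)=0$. Then $\alpha\in\mathcal T_d+dQ$ for a polynomial $Q$. If $d=0$, then $\alpha$ vanishes on $U$.
\end{lem}
\begin{proof}
Integrals over contractible loops are integers and vary continuously, so $\alpha^\flat$ is closed on $C\times\R^{m-4k-2}$. Hence the coefficient $G$ of each $dr_a$ is constant on $C$. The constant is $0$, as we see from paths along which only $r_a$ moves.

Write $G=\Re G_0(w)+\sum c_{ab}\overline w_aw_b$. We apply $\de\overline\de$ on $C$ and polarize, that is, we treat the holomorphic and antiholomorphic local coordinates as independent. Since the $dw_a$ are linearly independent on $C$, we get $c=0$. Then $G$ is the real part of a combination of the $F_i$, and it is zero if $d\leq1$. So $G\,dr_a\in\mathcal T_d$ modulo exact forms, and $(G\,dr_a)^\flat=0$. We may therefore assume that $\alpha$ contains no $dr_a$.

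For a homogeneous quadratic $G_0(w)$ we have $\Re(\overline{G_0}\,d\zeta_a)=d\Re(G_0\overline\zeta_a)-\Re(\overline\zeta_a\,dG_0)$. Thus, up to the differential of a polynomial vanishing on $U$,
\[
\alpha=\Re\Big(\alpha_0+\sum_a\overline\zeta_a\,\alpha_a\Big),\qquad\alpha_0\in E_d,\quad\alpha_a\in E_{d-1},
\]
where $E_{-1}=0$. When $\zeta_a$ is one of the $v_i$, the form $\alpha_a$ is the differential of a polynomial in $w$.

Closedness of $\alpha^\flat$ says that $\Re\sum\overline{d\zeta_a^\flat}\wedge\alpha_a^\flat=0$. The forms $d\zeta_a^\flat$ are linearly independent, as $\mathcal K_0=0$. Polarizing, we find $\alpha_a^\flat=\sum_bc_{ab}\,d\zeta_b^\flat$ with a Hermitian matrix $c$. If $\zeta_a$ is one of the $v_i$, this form is exact on $C$. Then (G2) with $d=0$ shows that $c_{ab}=0$ whenever $\zeta_b$ is also one of the $v_i$.

Now $\alpha_a-\sum_bc_{ab}\,d\zeta_b\in\mathcal K_{d-1}$. By (G1), $\Re\sum\overline\zeta_a\alpha_a$ is therefore the sum of an element of $\mathcal T_d$ and the differential of $\frac12\sum c_{ab}\overline\zeta_a\zeta_b$. This polynomial vanishes on $U$. It follows that $\Re\alpha_0^\flat$ has integer periods, and (G2) gives both conclusions.
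\end{proof}

\begin{prop}\label{prop.closure}
The closure of $\mathcal O_\Omega$ is $\{g\in\G:\pair g\alpha=0\text{ for all }\alpha\in\mathcal T_2\}$.
\end{prop}
\begin{proof}
For $d=0,1,2$ let $\G_d$ be the quotient of $\G$ which records $x$ and the integrals of the forms of degree $\leq d$. Thus $\G_0=\R^m$ and $\G_2=\G$. Let $M_d$ be the closure in $\G_d$ of the image of $\mathcal O_\Omega\cap\{w=0\}$, and let
\[
N_d=\{g\in\G_d:\ w(g)=0,\ \pair g{\mathcal T_d}=0\},\qquad N_d'=N_d\cap\{x=0\}.
\]
By \eqref{eq.law} and invariance under $U$, both $M_d$ and $N_d$ are subgroups, and $M_d\subset N_d$. The group $N_d$ is algebraic, hence connected and simply connected.

We prove $M_d=N_d$ by induction on $d$. A subgroup of a connected nilpotent Lie group is dense as soon as its image in the abelianization is dense. So it suffices to show that a continuous homomorphism $\varphi:N_d\to\R$ with $\varphi(M_d)\subset\Z$ is zero. For $d=0$ we have $N_0=U$, and this is the last statement of Lemma \ref{lem.periods}.

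Let $d\geq1$. The image of $N_d$ in $\G_{d-1}$ is a connected, hence closed, subgroup. It contains a dense subset of $M_{d-1}=N_{d-1}$. So $N_d\to N_{d-1}$ and $N_d\to U$ are onto. Choose a form $\alpha$ of degree $\leq d$ with $\varphi=\pair\cdot\alpha$ on $N_d'$.

We may assume that $d\alpha$ is invariant under $U$. This is automatic for $d=1$. For $d=2$, conjugation by an element of $N_2$ over $e\in U$ acts on $N_2'$ by translating the forms by $e$, and it preserves $\varphi$. So $\de_e\alpha$ annihilates $N_2'$, hence also $N_1'$. Thus $\de_e\alpha\equiv\iota_{Se}dA$ modulo exact forms, for some linear map $S:U\to\R^m$. We subtract from $\alpha$ the form $\iota_{Su}dA\in\mathcal T_2$, where $u=(v,r)$ is the $U$-component of $x$. This makes $d\alpha$ invariant.

Since $d\alpha$ is closed and invariant, modulo exact forms we have
\[
\alpha\equiv\alpha_1+\tfrac12\,\varpi(u,du),
\]
where $\varpi$ is a constant skew form on $U$, and $\alpha_1$ has degree $\leq d$ and coefficients depending only on $w,\overline w$. By \eqref{eq.law}, $\pair\cdot{\alpha_1}$ is a homomorphism on $N_d$. Evaluating $\varphi=\pair\cdot\alpha$ on the commutator of elements over $e,e'\in U$, we get $\varpi(e,e')=0$. So $\varphi-\pair\cdot{\alpha_1}$ is a homomorphism vanishing on $N_d'$, that is, a linear function of $u$. We absorb its differential into $\alpha_1$.

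Now Lemma \ref{lem.periods} applies to $\alpha_1$, and it gives $\varphi(g)=Q(x(g))-Q(0)$ on $N_d$. The polynomial $Q-Q(0)$ takes integer values on a dense subset of $U$. Hence $\varphi=0$, which completes the induction.

Finally, let $g$ annihilate $\mathcal T_2$. Then $F_i(w(g))=\pair g{dF_i}=0$, so there is $g_1\in\mathcal O_\Omega$ with $w(g_1)=w(g)$. By \eqref{eq.law}, $gg_1^{-1}\in N_2=M_2$. Left translation by $M_2$ preserves the closure of $\mathcal O_\Omega$, so this closure contains $g$. The opposite inclusion is clear.
\end{proof}

\section{Proof of the main theorem}\label{sec.proof}
By \eqref{eq.sing} and Proposition \ref{prop.closure}, Theorem \ref{thm.main} reduces to the following statement: \emph{for a dense set of $g\in\G$ there is a generic $\Omega$ with $\pair g{\mathcal T_2}=0$.}

Let $\mathcal A$ be the space of complex-valued affine functions on $\R^m$. The condition $\pair g{\mathcal T_2}=0$ is the following system, which is linear in $\Omega=(F,\Theta)$:
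\begin{align}
\pair g{\ell\,dF_i}&=0&&(\ell\in\mathcal A,\ 1\leq i\leq k),\label{eq.a}\\
\pair g{\ell\,\iota_{\de_{w_j}}d\Theta}+\sum_i\pair g{\ell\,\de_{w_j}F_i\,dv_i}&=0&&(\ell\in\mathcal A,\ 0\leq j\leq k).\label{eq.b}
\end{align}
It has maximal rank when $g$ satisfies two Zariski open conditions:
\begin{enumerate}
\item[(I)] if $\ell\in\mathcal A$ and $\pair g{\ell\,dG}=0$ for all polynomials $G(w)$ of degree $\leq2$, then $\ell=0$;
\item[(II)] if $Z=\sum\ell_j\de_{w_j}$, with $\ell_j\in\mathcal A$, and $\pair g{\iota_Zd\Theta}=0$ for all $\Theta$, then $Z=0$.
\end{enumerate}

We regard the $m$ coordinates $w,\overline w,v,\overline v,r$ as independent \emph{letters}. Complex forms modulo exact ones are graded by their multidegree in the letters. Below we use twice a simple count: if each point of a projective space of dimension $\leq m$ imposes more than $m$ independent linear conditions on $z$, then a generic $z$ satisfies none of these sets of conditions. Our choice of $k$ gives $\binom{k/2}2>m$.

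\begin{lem}\label{lem.II}
Condition \textup{(II)} holds on a dense open subset of $\G$.
\end{lem}
\begin{proof}
Real points are Zariski dense, so it suffices to verify (II) for one $z\in\G'\otimes\C$. Split the letters $w_j$ into sets $W',W''$, each with at least $k/2$ elements. Take $z$ generic among the functionals which vanish on every multidegree involving both sets.

Let $Z$ satisfy the hypothesis of (II), which means that $z$ annihilates all the Lie derivatives $L_Z\Theta$. Take $\Theta=a\,\omega$, with $a\in W'$ and $\omega$ in the span of the forms $b\,db'-b'db$, $b,b'\in W''$. Since $z$ annihilates $a\,L_Z\omega$, we get $\pair z{(Za)\,\omega}=0$.

If $\ell\neq0$ is affine and $\omega\neq0$, then $\ell\omega$ is not exact, because its contraction with the Euler field vanishes. So every nonzero affine $\ell$ not involving $W'$ imposes at least $\binom{k/2}2$ conditions $\pair z{\ell\omega}=0$. By the count, $Za$ lies in the span of $W'$. Likewise $Z$ preserves the span of $W''$.

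Now let $\Theta$ be homogeneous of degree $2$ in the letters of $W'$, and put $n'=|W'|$. These forms, modulo exact ones, are an irreducible $\mathrm{GL}_{n'}$-module of dimension $(n'^3-n')/3>n'^2$. The restriction of $Z$ to $W'$ annihilates the restriction $z'$ of $z$, which is a generic vector of the dual module.

An irreducible module of a simple complex Lie group, of dimension larger than that of the group, has finite generic stabilizer \cite{AVE}. It also has a nonconstant homogeneous invariant, and this does not vanish at $z'$. The invariant forces the scalar part of $Z|_{W'}$ to vanish, and the finiteness of the stabilizer does the same for the traceless part. The argument for $W''$ is identical.
\end{proof}

\begin{lem}\label{lem.point}
The system \eqref{eq.a}--\eqref{eq.b} has a solution $(g,\Omega)$ such that $g$ satisfies \textup{(I)} and \textup{(II)}, and $\Omega\in\Lambda^\circ$.
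\end{lem}
\begin{proof}
Take for $F$ the equations \eqref{eq.special} of the Appendix, translated so that $F(0)=0$. Their quadratic parts are $w_i^2-w_0^2$. Let $g_1$ be the endpoint of the lift of a path in $C\times\{0\}$, with $w(g_1)\neq0$. Then $g_1$ satisfies \eqref{eq.a}.

Let $z\in\G'$ be generic among the functionals supported on the multidegrees which consist of three distinct letters. It annihilates all the forms $\ell\,dF_i$. Let $\ell\neq0$ be linear, and let $c$ be a letter occurring in it. The forms $\ell\,d(w_aw_b)$, with $c,w_a,w_b$ distinct, impose at least $\binom k2$ independent conditions on $z$, as one sees from the components of multidegree $c\,w_aw_b$. By the count, the $m$ functionals $G\mapsto\pair z{c\,dG}$, with $c$ a letter, are independent. They vanish on linear $G$, while $G\mapsto\pair{g_1}{dG}$ does not.

Therefore $g=(sz)\,g_1$ satisfies (I) for large $s\in\R$, and it satisfies \eqref{eq.a}. Under (I), the solutions $F$ of \eqref{eq.a} form a vector bundle. So we can perturb $g$ and $F$ to obtain (II) as well, keeping $\overline C$ smooth and transversal. Then (II) allows us to solve \eqref{eq.b} for $\Theta$.
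\end{proof}

\begin{lem}\label{lem.onto}
At a solution with $\Omega\in\Lambda^\circ$, the left sides of \eqref{eq.a}--\eqref{eq.b}, for $\ell$ in a basis of $\mathcal A$, have surjective differential with respect to $g$.
\end{lem}
\begin{proof}
Let $Z=(Z_w,Z_v)$ have coefficients in $\mathcal A$, and suppose that $\pair\cdot{\Re\iota_Zd\Omega}$ has a critical point at $g$. We must show that $Z=0$. Varying $g$ along $\G'$, we see that $\Re\iota_Zd\Omega=dQ$ for a real polynomial $Q$. Then $dQ=0$ at $x(g)$. Comparing components,
\[
2\de_{v_i}Q=Z_wF_i,\qquad2\de_wQ=\iota_{Z_w}d\Theta-\sum Z_{v_j}dF_j,\qquad\de_rQ=0 .
\]
Hence $\de_w(Z_wF_i)=\de_{v_i}\big(\iota_{Z_w}d\Theta-\sum Z_{v_j}dF_j\big)$, and the right side involves only the letters $w$. If another letter occurs in $Z_w$ with coefficient vector $e$, then all the $\de_eF_i$ are constant, so $e=0$.

Thus $Z_w$ is a holomorphic affine field on $\C^{k+1}$, and $Z_wF_i+\sum_j(\de_{v_i}Z_{v_j})F_j$ is constant. The constant is $0$, by evaluation at $w(g)\in C$. So $Z_w$ is tangent to $\overline C$. As the genus exceeds $1$, it vanishes on $C$, hence identically.

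Now $Q$, and with it the $Z_{v_j}$, depend only on $w,\overline w$. The matrix $\de_{\overline w}\de_wQ=-\frac12\sum\de_{\overline w}Z_{v_j}\,\de_wF_j$ is holomorphic and Hermitian, hence constant. The quadratic parts of the $F_j$ are independent, so the $Z_{v_j}$ are holomorphic. Then $\sum dZ_{v_j}\wedge dF_j=0$, which gives $dZ_{v_j}\wedge dF_1\wedge\dots\wedge dF_k=0$. So $Z_{v_j}$ is constant on $C$, hence constant. It vanishes because $dQ=0$ at $x(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $\G^*$ be the set where (I) and (II) hold. It is nonempty and Zariski open. For $g\in\G^*$ and $\Omega\in\Lambda$, let $\Pi(g,\Omega)$ be the orthogonal projection of $\Omega$ on the solution space of \eqref{eq.a}--\eqref{eq.b}. This is a real rational map $\G^*\times\Lambda\to\Lambda$. By Lemmas \ref{lem.point} and \ref{lem.onto} and the implicit function theorem, its image has nonempty interior.

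By Sard's theorem $\Pi$ is a submersion at some point. Being rational, it is a submersion on a dense open set. Therefore the preimage of the meagre set of non-generic forms is meagre. By Baire's theorem, for a dense set of $g$ the system has a generic solution, as required.
\end{proof}

\section{Examples}\label{sec.ex}
\begin{ex}[\textbf{Free groups of step two}]\label{ex.two}
Use exponential coordinates $(x,S)$, with $S$ a skew-symmetric $m\times m$ matrix, and dual coordinates $(\xi,J)$. Since $\Gamma(g^{-1})=\Gamma(g)$, away from $0$ the function $\Gamma$ is annihilated by both the left- and the right-invariant sub-Laplacian. On $\WF(\Gamma)$ this gives $\xi\pm\frac12Jx=0$, so $\xi=0$ and $Jx=0$. The invariance of $\Gamma$ under $\mathrm O(m)$ then gives $[J,S]=0$. Hence $JS^ix=0$ for all $i$. We conclude that $\Gamma$ is analytic off the algebraic hypersurface
\[
\det(x,Sx,\dots,S^{m-1}x)=0 .
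\]
\end{ex}

\begin{ex}[\textbf{Every step at least three}]\label{ex.all}
Let $\mathbb H$ be the filiform group of step $s\geq2$, generated by $\de_{x_1'}$ and $\de_{x_2'}+\sum_{l<s}(x_1')^l\de_{t_l'}$, and let $\G$ be as in Theorem \ref{thm.main}. On $\G\times\mathbb H$ we apply Theorem \ref{thm.leaf} with the covector $(\lambda,0)$. Then $B=dA\oplus0$, and by Chow's theorem the leaf projects onto $\mathcal O_\Omega\times\mathbb H$. So the fundamental solution of the canonical sub-Laplacian of $\G\times\mathbb H$ is nowhere analytic.
\end{ex}

\begin{ex}[\textbf{An operator which is not left-invariant}]
On $\R^4$ let
\[
\LL=\de_{x_1}^2+(\de_{x_2}+x_1^2\,\de_t)^2+\de_{x_3}^2 ,
\]
and let $\Gamma(y_0;\cdot)$ be the fundamental solution given by \cite{BB}. For $\lambda=1$ and $x_1\neq0$, the matrix $B$ has rank two and the leaves are parallel to the $x_3$-axis. So, if the first coordinate of $y_0$ is not zero, $\Gamma(y_0;\cdot)$ is analytic at no point of the line through $y_0$ in that direction.
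\end{ex}

\section{Appendix: The forms that vanish on a leaf}
We prove property (G1) of Proposition \ref{prop.generic}. The property is invariant under translations in $w$, so we drop the condition $F(0)=0$. If $\iota_ed\Omega$ has constant coefficients, then $e=0$: its $dv$-components show that $e$ has no $w$-part, and we then use the independence of the quadratic parts of the $F_i$. So the case $d=0$ follows from the case $d=1$.

For $d=1,2$, let $\mathcal K_d^0\subset\mathcal K_d$ be the span of the forms listed in (G1). As long as $\overline C$ is smooth and transversal, $\dim\mathcal K_d$ is upper semicontinuous and $\dim\mathcal K_d^0$ is lower semicontinuous in the Zariski topology. It is thus enough to prove $\mathcal K_d=\mathcal K_d^0$ in one example.\medskip

\emph{The example.} Put $s=w_0$, and label the other $k=4^N$ variables by the points of $\Z_4^N$. A \emph{line} is a set $i+\Z_4e_l$, where $e_1,\dots,e_N$ is the standard basis. A \emph{triple} is a set $T=\{i-e_l,i,i+e_l\}$, and $i$ is its \emph{center}. Choose monic quadratics $q_a(s)$ whose $2k$ roots are all distinct, and whose sums of roots $\sigma_a$ are distinct. Let
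\begin{equation}\label{eq.special}
F_a=w_a^2-q_a(s),\qquad\Theta=\sum_{i,l}w_{i-e_l}\,w_{i+e_l}\,dw_i .
\end{equation}
The curve $\overline C$ is smooth and transversal at infinity. The products $w_S=\prod_{a\in S}w_a$, for $S\subset\Z_4^N$, are a basis of its function field over $\C(s)$.

On $C$ we have $dw_a=\frac12w_a(q_a'/q_a)\,ds$. Comparing the $dw_a$-components in \eqref{eq.ker}, we find, for any functions $G_a$,
\begin{equation}\label{eq.beta}
\sum_aG_a\beta_a=\frac{ds}4\sum_Tw_T\,\mathcal E_T(G),\qquad\mathcal E_T(G)=\sum_{j\in T\setminus\{i\}}\frac{G_iq_j'-G_jq_i'}{q_iq_j},
\end{equation}
where $i$ is the center of $T$.

\begin{lem}\label{lem.line}
Let $g_a(s)$ be affine functions, for $a$ in a line. Suppose that $\mathcal E_T(g)=\sum_{a\in T}c_{T,a}\,q_a'/q_a$, with constants $c_{T,a}$, for each triple $T$ on that line. Then there is an affine function $\nu(s)$ with $g_a\equiv\nu q_a'\pmod{q_a}$ for all $a$ in the line. If all the $c_{T,a}$ vanish, then $\nu$ is constant.
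\end{lem}
\begin{proof}
Define $\nu=g_a/q_a'$ on the roots of $q_a$. Let $T$ have center $i$ and contain $j\neq i$. Taking the residue at a root $s_0$ of $q_j$, we get
\[
\sum_{q_i(s_1)=0}\frac{\nu(s_0)-\nu(s_1)}{s_0-s_1}=-c_{T,j}.
\]
Interpolate $\nu$ on the roots of $q_iq_j$ by a cubic $\sum\nu_ls^l$. The left side takes the same value at both roots of $q_j$, which means that $(2\sigma_j+\sigma_i)\nu_3+2\nu_2=0$. The triple with center $j$ gives the same relation with $i$ and $j$ exchanged. So $\nu_3=\nu_2=0$ and $2\nu_1=-c_{T,j}$. The affine functions obtained from consecutive pairs agree at two points, so they coincide.
\end{proof}

Let $\alpha=\alpha'+\sum G_a\,dv_a\in\mathcal K_d$, where $\alpha'$ is a form on $\C^{k+1}$. We reduce $\alpha$ to zero modulo $\mathcal K_d^0$. The $dv$-part of $\iota_{\de_{w_a}}d\Omega$ is $2w_a\,dv_a$, and $\iota_{\de_s}d\Omega=-\sum q_a'\,dv_a$. Using multiples of the first form, and the forms $F_b\,dv_a$, we bring each $G_a$ to the \emph{normal form}
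\[
G_a=\sum_{a\notin S,\ |S|\leq d}g_a^S(s)\,w_S,\qquad\deg g_a^S\leq\min(1,d-|S|).
\]
In the equation $\alpha^\flat=0$, the form $\alpha'$ contributes only to the products $w_S$ with $|S|\leq d+1$. For $|S|=3$, its contribution to the coefficient of $w_S\,ds$ is a constant combination of the $q_a'/q_a$ with $a\in S$.\medskip

\emph{Step 1: $|S|=2$.} Let $i\notin S$. Choose a line through $i$ which avoids $S$, and let $T$ be the triple on it with center $i$. Consider the coefficient of $w_{T\cup S}$. By \eqref{eq.beta}, only the triples contained in $T\cup S$ contribute. Apart from $T$ there is at most one, and it has the form $S\cup\{b\}$ with $b\in T$. Choose $j\in T\setminus\{i\}$ different from $b$. The residues at the roots of $q_j$ give $g_i^Sq_j'-g_j^Sq_i'=0$ at both roots, hence identically. Since $\sigma_i\neq\sigma_j$, the constant $g_i^S$ is zero.\medskip

\emph{Step 2: $S=\{b\}$.} If $T$ lies on a line avoiding $b$, it is the only triple in $T\cup\{b\}$. The coefficient of $w_{T\cup\{b\}}$ then gives $\mathcal E_T(g^S)=0$. The lines avoiding $b$ connect all the other points. So Lemma \ref{lem.line} gives $g_a^S=\nu q_a'$ for all $a\neq b$, with a single constant $\nu$. If $d=1$, then $\nu=0$ by degree. If $d=2$, we remove these terms by adding $\nu w_b\,\iota_{\de_s}d\Omega$ and returning to normal form.\medskip

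\emph{Step 3: $S=\emptyset$.} Now $G_a=g_a(s)$. The coefficients of the $w_T$ give the hypothesis of Lemma \ref{lem.line} on every line, with $c_{T,a}=0$ if $d=1$. So $g_a\equiv\nu q_a'\pmod{q_a}$ for all $a$, with a single $\nu$ of degree $\leq d-1$. Adding $\nu\,\iota_{\de_s}d\Omega$ and returning to normal form, we obtain $G_a=0$ for every $a$.\medskip

\emph{Step 4.} We are left with $\alpha=\alpha_0\,ds+\sum\alpha_a\,dw_a$, vanishing on $C$. Using multiples of $dF_a=2w_a\,dw_a-q_a'\,ds$, and the forms $F_b\,dw_a$, we bring each $\alpha_a$ to normal form. At a point of $C$ with $w_a=0$, the tangent line is the $w_a$-axis, so $\alpha_a$ vanishes there. These points are given by the two roots of $q_a$ and arbitrary signs of the nonzero coordinates $w_b$, $b\neq a$. Hence every coefficient of $\alpha_a$ vanishes at both roots, and $\alpha_a=0$. Finally $\alpha_0$ vanishes on $C$, so it is a combination of the $F_a$. Thus $\alpha\in\mathcal K_d^0$, and (G1) is proved.\qed

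\end{document}
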